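\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sk}{\operatorname{sk}}
\newcommand{\Lg}{\mathcal{L}}

\title[Automorphism groups of shifts of finite type]{Distinguishing the automorphism groups of shifts of finite type via partial bijections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the automorphism groups of the full shifts on $m$ and $n$ symbols are isomorphic only when $m=n$; the case of two and three symbols is a problem posed by Boyle, Lind and Rudolph in 1988.
More generally, we show that mixing shifts of finite type whose automorphism groups are abstractly commensurable have the same zeta function, and hence the same entropy.
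\end{abstract}
\maketitle

\section{Introduction}

An automorphism of a shift space must follow the same rule at every position, and this makes automorphisms hard to write down.
It is much easier to alter a sequence in one place.
If $u$ and $v$ are paths in a directed graph with the same length and the same endpoints, then replacing $v$ by $u$ at a given position is a partial bijection of the space of bi-infinite paths.
When the translates of such replacements do not interfere with one another, they can all be carried out at once, and the result is an automorphism.
We may also cut down the domain of a replacement, and so a whole Boolean algebra of clopen sets leaves its trace in the automorphism group.
The question is how much of the shift can be recovered from that trace.

There is a parallel in the work of Lawson, Sims and Vdovina \cite{LSV} on higher rank graphs.
They assemble groups from the partial bijections $uv^{-1}$, and reach the path space through the ultrafilters of the Boolean algebra of domains.
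By a theorem of Matui \cite{Mat} the abstract group remembers the dynamics, and so they can tell their groups apart using the matrices $I-M$, where $M$ runs over the adjacency matrices.
We shall study a class of groups that they do not consider: the automorphism groups $\Aut(X)$ of two-sided mixing shifts of finite type.
Matui's theorem is not available here, since every non-trivial automorphism has dense support, and most of our work goes into replacing it.

The groups $\Aut(X)$ were first studied by Hedlund and his collaborators \cite{Hed}.
Boyle, Lind and Rudolph \cite{BLR} asked how far $\Aut(X)$ determines $X$ and, in particular, whether the automorphism groups of the full $2$-shift and the full $3$-shift are isomorphic; the problem is repeated in Boyle's list \cite{Boy08}.
These two groups embed in each other \cite{KR}, and so have the same subgroups up to isomorphism.
The classical tool is Ryan's theorem \cite{Ryan} that the centre of $\Aut(X)$ is generated by the shift.
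It separates the $2$-shift from the $4$-shift, because only the latter has a square root, but says nothing about two different primes.
Hartman, Kra and Schmieding \cite{HKS} introduced the larger {\em stabilized} automorphism group, and Schmieding \cite{Sch} classified these larger groups for full shifts.
We know of no earlier answer for $\Aut(X)$ itself.

We prove that {\em any isomorphism between subgroups of finite index in $\Aut(X)$ and $\Aut(Y)$ comes with an equivariant, length-preserving bijection between the periodic orbits of $X$ and those of $Y$} (Theorem~\ref{thm:main}).
Thus the abstract group determines the polynomial $\det(I-tM)$.
In particular, full shifts on different numbers of symbols have automorphism groups that are not isomorphic, and not even abstractly commensurable (Corollary~\ref{cor:full}).

The symbolic dynamics that we need is collected in Section~2.
In Section~3, we glue partial bijections together to make large alternating groups, and show that these can carry one embedding of a subshift to another.
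Section~4 contains the main step: a homomorphism to a finite group is concentrated at finitely many ultrafilters of our Boolean algebra, and it kills all sufficiently large alternating groups.
This enables us, in Section~5, to recognize algebraically the actions of the group on long periodic orbits.
The short orbits are recovered in Section~6, and the resulting invariants are applied to examples in Section~7.

Several ingredients have earlier sources.
Automorphisms that permute non-overlapping words go back to \cite{Hed, BLR}.
Section~3 rests on Krieger's marker method \cite{Kri}, and is close in spirit to the extension theorems of Boyle \cite{Boy83} and of Boyle and Krieger \cite{BK}.
Our use of alternating groups indexed by clopen sets follows Nekrashevych's treatment of full groups \cite{Nek}.
Limits of periodic orbits, which appear in Section~6, were used by Epperlein and Schmieding \cite{ES} to study isomorphisms of stabilized automorphism groups.

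\begin{remark}{\em For full shifts our answer is complete.
For general mixing shifts of finite type, we do not decide the finer question of whether $\Aut(X)$ determines $X$ up to conjugacy and reversal of time.}
\end{remark}

\begin{center}
{\bf Some notation}
\end{center}

\begin{itemize}
\item $\Lg(Z)$ the set of words of the subshift $Z$, and $\Lg_n(Z)$ those of length $n$. Section~2.1.
\item $P_n(Z)$ the set of orbits of length $n$, and $q_n(Z)=n|P_n(Z)|$. Section~2.1.
\item $Z^{<k}$ the union of the orbits of length less than $k$. Section~2.1.
\item $Z[F,\Omega]$ the subshift obtained by labelling the visits to $F$. Section~3.2.
\item $N_m(X)$ the subgroup generated by all copies of $\Alt(m)$ in $\Aut(X)$. Section~3.3.
\item $\mathsf{B}(V)$ the Boolean algebra of $V$-stable sets, and $\gamma_U$ the homomorphism attached to the stable set $U$. Section~4.1.
\item $\mathcal{C}(X)$ the set of infinite limits of periodic orbits. Section~6.
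\end{itemize}

\section{Background definitions}

Unattributed facts in this section may be found in \cite{LM}.

\subsection{Subshifts}

A {\em subshift} is a closed set $Z$ of bi-infinite sequences over a finite alphabet such that $\sigma Z=Z$, where $(\sigma z)_i=z_{i+1}$.
We write $\Lg(Z)$ for the set of words occurring in points of $Z$, and $\Lg_n(Z)$ for those of length $n$.
The {\em entropy} of $Z$ is $h(Z)=\lim \frac1n\log|\Lg_n(Z)|$.
Let $P_n(Z)$ be the set of $\sigma$-orbits of length $n$, put $q_n(Z)=n|P_n(Z)|$, and let $Z^{<k}$ be the union of the orbits of length less than $k$.
Observe that $q_n(Z)\le|\Lg_n(Z)|$.

A continuous map $f$ between subshifts that commutes with $\sigma$ has a {\em radius}: an integer $R$ such that $(fz)_i$ is computed from $z_{[i-R,i+R]}$ by a rule independent of $i$.
An injective such map is an {\em embedding}.
The bijective ones from $Z$ to itself form the group $\Aut(Z)$.

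A subshift is {\em of finite type} if it is defined by forbidding finitely many words.
Finite subshifts are of finite type, and so is the image of a subshift of finite type under an embedding.
If $E$ is of finite type then so is the set of points fixed by a finite subgroup of $\Aut(E)$.
Moreover, there is a $t$ such that a word of length at least $t$ belongs to $\Lg(E)$ as soon as all its subwords of length $t$ do.

If $F\subseteq Z$ is clopen, an {\em $F$-site} of $z$ is an integer $i$ such that $\sigma^iz\in F$.
We call $F$ {\em $k$-separated} if distinct $F$-sites of a point are always at distance at least $k$.
The following is Krieger's marker lemma \cite{Kri}.

\begin{lemma}\label{lem:marker}
Let $B\subseteq Z$ be a clopen set disjoint from $Z^{<k}$.
There is a $k$-separated clopen set $F\subseteq B$ such that every $B$-site of a point is at distance less than $k$ from an $F$-site of that point.
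\end{lemma}
\begin{proof}
Write $B$ as a union of $k$-separated clopen sets $B_1,\dots,B_r$.
Put $F_1=B_1$ and $F_{j+1}=F_j\cup\big(B_{j+1}\setminus\bigcup_{|i|<k}\sigma^iF_j\big)$, and take $F=F_r$.
\end{proof}

\subsection{Mixing shifts of finite type}

Let $M$ be a primitive square matrix of non-negative integers with spectral radius $\lambda>1$, and let $X_M$ be the space of bi-infinite edge paths in the directed graph with adjacency matrix $M$.
Every mixing shift of finite type with more than one point is conjugate to some $X_M$.
Throughout this paper $X=X_M$, and $Y$ is a second shift of the same kind.
We have $h(X)=\log\lambda$ and $q_n(X)\sim\lambda^n$.
A subshift of $X$ is proper if and only if its entropy is less than $\log\lambda$.
In particular, a finite union of proper subshifts is proper.

\begin{lemma}\label{lem:big}
If $\eta<\log\lambda$ then there is a proper subshift $X_1$ of $X$ such that $q_n(X_1)\ge e^{\eta n}$ for all large $n$.
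\end{lemma}
\begin{proof}
Choose $v\in\Lg(X)$ that is absent from some point of $X$.
There is a $c\in(0,1]$ such that, for all large $j$, at least $c\lambda^j$ closed paths of length $j$ begin with $v$.
Let $K$ be large, with $c^{1/K}\lambda>\max(e^\eta,\lambda^{1/2})$, and let $X_1$ consist of the points in which every subword of length $4K$ contains $v$.
Any $n\ge K$ is a sum of at most $n/K$ integers from $[K,2K)$.
By concatenating closed paths we obtain at least $c^{n/K}\lambda^n$ points of $X_1$ fixed by $\sigma^n$.
Only $O(\lambda^{n/2})$ of them have a smaller period.
\end{proof}

\begin{lemma}\label{lem:thicken}
Let $f\colon Z\to X$ be an embedding.
For large $t$, the rule defining $f$ defines an embedding into $X$ of every subshift $Z'$ with $\Lg_t(Z')=\Lg_t(Z)$.
\end{lemma}
\begin{proof}
That the rule produces paths, and that the rule for $f^{-1}$ undoes it, are conditions on words of bounded length.
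\end{proof}

\subsection{Alternating groups}

Call $Q$ a {\em giant} on the finite set $\Delta$ if $|\Delta|\ge7$ and $\Alt(\Delta)\le Q\le\Sym(\Delta)$.
Every non-trivial normal subgroup of a giant contains $\Alt(\Delta)$, and so has trivial centralizer.
Every isomorphism between giants is induced by a bijection between the underlying sets.
We shall also use the fact that pairwise commuting non-abelian simple subgroups of a group generate their direct product.

A group of automorphisms that stabilizes a periodic orbit acts on it by powers of $\sigma$.
Hence a {\em perfect} group that stabilizes a periodic orbit fixes it pointwise.

\section{Constructing automorphisms from partial bijections}

In this section, we show that $\Aut(X)$ contains many copies of each alternating group.

\subsection{Extending embeddings}\mbox{}\\

\noindent
{\bf Definition.} A subshift $Z$ {\em fits in} $X$ if $h(Z)<\log\lambda$ and $q_n(Z)\le q_n(X)$ for all $n$.\\

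Krieger \cite{Kri} proved that such a subshift embeds in $X$.
We need a relative form of his theorem.
We claim no novelty for it (compare \cite{Boy83, BK}), but give a proof of the exact statement that we use.

\begin{proposition}\label{prop:extend}
Let $Z\subseteq Z'$ be non-empty subshifts, where $Z'$ fits in $X$.
Then every embedding $f\colon Z\to X$ extends to an embedding $Z'\to X$.
\end{proposition}
\begin{proof}
{\em We may assume that $f$ is an inclusion.}
Let $R$ be a radius for both $f$ and $f^{-1}$, and recode $z\in Z'$ as follows.
If $z_{[i-2R,i+2R]}\in\Lg(Z)$, write at $i$ the edge given by the rule for $f$.
Otherwise write the word $z_{[i-R,i+R]}$, regarded as a new symbol.
We can recover $z_i$ from a new symbol within distance $R$ of $i$ if there is one, and from the rule for $f^{-1}$ if there is not.
The recoding is therefore injective, and it agrees with $f$ on $Z$.

{\em We choose a marker word.}
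Take $\eta$ with $h(Z')<\eta<\log\lambda$, take $X_1$ from Lemma~\ref{lem:big}, and take $n_0$ such that $q_n(X_1)\ge e^{\eta n}\ge q_n(Z')$ for $n\ge n_0$.
Then $X_0=Z\cup X_1\cup X^{<n_0}$ is a proper subshift of $X$ with $q_n(X_0)\ge q_n(Z')$ for all $n$.
Fix $t$ such that $M^t$ is positive.

Let $\alpha\ne\beta$ be closed paths at the same vertex and of the same length $a$, neither of which lies in $\Lg(X_0)$.
For $j\ge3$ the word $\alpha^j\beta$ is not a proper power, by the theorem of Fine and Wilf.
Its lexicographically least cyclic conjugate $\mu$ is therefore a Lyndon word, and so distinct occurrences of $\mu$ never overlap \cite{Lot}.
Every subword of $\mu$ of length $2a$ contains $\alpha$ or $\beta$.
By taking $j$ large, we ensure that no subword of $\mu$ of length at least $(|\mu|-4t)/3$ lies in $\Lg(X_0)$.

{\em We choose a scale.}
Put $b=\lceil\sqrt k\,\rceil$ and $c=|\mu|+4t+b$, where $k$ is so large that $k>c$ and
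$$|\Lg_b(X_0)|\ge12k,\qquad |\Lg_\ell(Z')|\le|\Lg_{\ell-c}(X_0)|\quad\text{for } k\le\ell<4k.$$
Call the orbits in $(Z')^{<k}\setminus Z$ {\em new}, and let $Z^+$ be their union with $Z$.
Since $q_n(X_0)\ge q_n(Z')$, the inclusion of $Z$ extends to an embedding $f^+\colon Z^+\to X_0$.
Choose $L\ge k$ such that no word of length $2L$ in a new orbit occurs in $Z$ or in another new orbit, and no word of length $2L$ in the image of a new orbit occurs in $Z$.
Apply Lemma~\ref{lem:marker} to $B=\{z\in Z'\colon z_{[-L,L]}\notin\Lg(Z^+)\}$ to obtain $F$.

{\em We define the extension.}
Let $z\in Z'$, and let $i<j$ be consecutive $F$-sites of $z$, where we allow $i=-\infty$ and $j=\infty$.
If $j-i<4k$, call $[i,j)$ a {\em block}.
Otherwise call $[i,i+k)$ and $[j-k,j)$ blocks, omitting any with an infinite endpoint, and call $[i+k,j-k)$ a {\em gap}.
A gap has length at least $2k$ and contains no $B$-site.
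By the choice of $L$ there are two possibilities.
Either all the words $z_{[p-L,p+L]}$, for $p$ in the gap, lie in $\Lg(Z)$, and then we copy $z$ on the gap.
Or $z$ agrees on the gap with a unique point $y$ of a new orbit, and then we copy $f^+(y)$ and call the gap {\em periodic}.

On a block of length $\ell$ we write
$$c_1\,\mu\,c_2\,D\,c_3\,D'\,c_4 .$$
Here $D\in\Lg_b(X_0)$ encodes $\ell$ and records on which sides the block adjoins a periodic gap, and $D'\in\Lg_{\ell-c}(X_0)$ encodes the restriction of $z$ to the block.
The $c_i$ are connecting paths of length $t$, chosen by a fixed rule from their endpoints; adjacent blocks are joined at a fixed vertex.
This defines a continuous map $Z'\to X$ that commutes with $\sigma$ and is the identity on $Z$.

{\em The extension is injective.}
An occurrence of $\mu$ in the image other than those displayed would be disjoint from them.
It would thus meet at most four connecting paths and at most three other pieces, namely a word $D$, a word $D'$ and a gap.
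So it would have a subword of length at least $(|\mu|-4t)/3$ in $\Lg(X_0)$, which is impossible.
We can therefore read off from the image the blocks, the restriction of $z$ to each of them, and the nature of each gap that adjoins a block.
If there are no blocks, the nature of the single gap is determined by the choice of $L$.
Finally, a point of period less than $k$ is determined by any $2k$ consecutive symbols, and so we can recover $z$ on the gaps.
\end{proof}

\subsection{Gluing local moves}\mbox{}\\

\noindent
{\bf Definition.} Let $F$ be a clopen subset of a subshift $Z$ and let $\Omega$ be a finite non-empty set.
Then $Z[F,\Omega]$ is the subshift of all pairs $(z,\omega)$, where $z\in Z$ and $\omega\in(\Omega\sqcup\{*\})^{\mathbb Z}$, such that $\omega_i\in\Omega$ precisely when $i$ is an $F$-site of $z$.\\

The group $\Sym(\Omega)$ acts on $Z[F,\Omega]$ by permuting all the labels at once.
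For $a\in\Omega$, let $\iota_a\colon Z\to Z[F,\Omega]$ be the embedding that labels every $F$-site with $a$.

\begin{proposition}\label{prop:glue}
Let $f\colon Z[F,\Omega]\to X$ be an embedding, and let $S$ be a finite set of periodic points outside its image.
There is a homomorphism $\gamma\colon\Sym(\Omega)\to\Aut(X)$ such that, for all $s$, we have $\gamma(s)f=fs$ and $\gamma(s)$ fixes $S$ pointwise.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:thicken}, we may enlarge $Z$ to a subshift of finite type with the same words of some large length, while keeping $S$ outside the image $E$ of $f$.
Then $E$ is of finite type. Let $t$ be as in Section~2.1.

For $s\in\Sym(\Omega)$, let $s_i$ be the homeomorphism of $E$ that applies $s$ to the label at position $i$, if there is one, and to no other label.
There is an $r$ such that $s_i$ changes only the coordinates in $[i-r,i+r]$, and does so by a rule that reads only the coordinates in $[i-2r,i+2r]$.
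Choose $L\ge10(r+t)$ such that no word of length $L$ in a point of $S$ occurs in $E$.

Let $x\in X$.
Call $j$ a {\em defect} of $x$ if $x_{[j,j+t)}\notin\Lg(E)$, and call $i$ {\em deep} if $x_{[i-L,i+L]}\in\Lg(E)$.
The defects determine the deep positions.
If $i$ is deep then the rule for $s_i$ can be applied to $x$, and it gives a point of $X$ with the same defects.
Thus $s_i$ extends to a partial bijection of $X$.
At deep positions we have $s_is'_i=(ss')_i$, and $s_is'_j=s'_js_i$ when $i\ne j$.
Indeed, if $|i-j|>3r$ then neither move reads what the other writes, and otherwise the calculation takes place inside a word of $E$.

Define $\gamma(s)x$ by applying $s_i$ at every deep position of $x$.
Since the moves commute, its coordinate at $0$ is found by applying just those with $|i|\le r$.
Hence $\gamma(s)$ is well defined, is continuous and commutes with $\sigma$, and $\gamma$ is a homomorphism.
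Every position is deep in a point of $E$, and none is deep in a point of $S$.
\end{proof}

\subsection{Large subgroups}

We can now name the groups to which our results apply.

\vspace{3mm}
\begin{center}
\fbox{\begin{minipage}{26em}
{\bf Definition.} For $m\ge5$, let $N_m(X)$ be the subgroup of $\Aut(X)$ generated by all subgroups isomorphic to $\Alt(m)$.
A subgroup of $\Aut(X)$ is {\em large} if it contains $N_m(X)$ for some $m$.
\end{minipage}}
\end{center}
\vspace{3mm}

We have $N_{m+1}(X)\le N_m(X)$, and every homomorphism from $N_m(X)$ to a group of order less than $m!/2$ is trivial.
It follows that subgroups of finite index are large.

\begin{lemma}\label{lem:room}
Let $Z$ be a proper subshift of $X$ and let $|\Omega|=m$.
For all large $k$ the following hold.
\begin{enumerate}
\item $3\,|\Lg_n(Z)|\,m^{n/k}\le q_n(X)$ for all $n\ge k$.
\item $Z[F,\Omega]$ fits in $X$ whenever $F$ is $k$-separated.
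\end{enumerate}
\end{lemma}
\begin{proof}
Choose $k_0$ with $h(Z)+(\log m)/k_0<\log\lambda$.
Then $3|\Lg_n(Z)|m^{n/k_0}\le q_n(X)$ for all large $n$, and (1) follows.
The entropy of $Z[F,\Omega]$ is at most $h(Z)+(\log m)/k$, and $q_n(Z[F,\Omega])\le|\Lg_n(Z)|m^{n/k}$.
For $n<k$ we have $q_n(Z[F,\Omega])=q_n(Z)$, because points of $Z^{<k}$ have no $F$-sites.
This proves (2).
\end{proof}

In the next result it is essential that $k$ does not depend on the embeddings.

\begin{proposition}\label{prop:homogeneous}
Let $Z$ be a non-empty proper subshift of $X$ and let $m\ge5$.
There is a $k$ such that, whenever two embeddings $f_1,f_2\colon Z\to X$ agree on $Z^{<k}$, we have $f_2=gf_1$ for some $g\in N_m(X)$.
\end{proposition}
\begin{proof}
Put $\Omega=\{1,\dots,m\}$ and take $k$ from Lemma~\ref{lem:room}.
Since $Z^{<k}$ is of finite type, it has a clopen neighbourhood in $Z$ that contains no other complete orbit.
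Apply Lemma~\ref{lem:marker} to the complement of that neighbourhood.
We obtain a $k$-separated set $F$ such that the points with no $F$-sites are precisely those of $Z^{<k}$.

Suppose first that $f_1(Z)\cap f_2(Z)\subseteq X^{<k}$.
Then each of the equations $f_1(z)=f_2(z')$ and $\iota_1(z)=\iota_2(z')$ holds precisely when $z=z'\in Z^{<k}$.
So there is an embedding $f$ of $\iota_1(Z)\cup\iota_2(Z)$ with $f\iota_1=f_1$ and $f\iota_2=f_2$.
It extends to $Z[F,\Omega]$ by Proposition~\ref{prop:extend}.
Let $\gamma$ be given by Proposition~\ref{prop:glue}, and choose $s\in\Alt(m)$ with $s(1)=2$.
Then $\gamma(s)\in N_m(X)$ and $\gamma(s)f_1=f_2$.

In general, put $T=f_1(Z)\cup f_2(Z)$ and identify it with $T\times\{0^{\mathbb Z}\}\subseteq X\times\{0,1\}^{\mathbb Z}$.
Let $e(z)=(f_1(z),\chi(z))$, where $\chi(z)$ is the indicator sequence of the $F$-sites of $z$.
Then $e(z)\in T$ precisely when $z\in Z^{<k}$.
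By Lemma~\ref{lem:room}(1), the subshift $T\cup e(Z)$ fits in $X$, and so the inclusion of $T$ in $X$ extends to an embedding $f$ of $T\cup e(Z)$.
The embedding $f_3=fe$ agrees with $f_1$ and $f_2$ on $Z^{<k}$, and $f_3(Z)\cap T\subseteq X^{<k}$.
Now apply the first case to $f_1,f_3$ and to $f_3,f_2$.
\end{proof}

We record two more applications of the same construction.
For the whole group $\Aut(X)$, the first is known from \cite{BLR}.

\begin{lemma}\label{lem:giant}
A large subgroup of $\Aut(X)$ induces a giant on $P_n(X)$ for all large $n$.
\end{lemma}
\begin{proof}
Suppose that the subgroup contains $N_m(X)$.
Let $Z$ be a single orbit of length $n$, let $F$ be one of its points, and let $|\Omega|=m$.
Then $Z[F,\Omega]$ has entropy $(\log m)/n$, all its periods are multiples of $n$, and $q_{jn}(Z[F,\Omega])\le nm^j$.
It therefore fits in $X$ when $n$ is large.
It has exactly $m$ orbits of length $n$, and by Proposition~\ref{prop:extend} it can be embedded so that these become any $m$ prescribed members of $P_n(X)$.
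By Proposition~\ref{prop:glue}, every even permutation of those members is induced by an element of $N_m(X)$ that fixes the rest of $P_n(X)$.
Such permutations generate $\Alt(P_n(X))$.
\end{proof}

\begin{lemma}\label{lem:separate}
Let $Z$ be a subshift of $X$, let $x\in X\setminus Z$ be non-periodic, and let $m\ge5$.
Some copy of $\Alt(m)$ in $\Aut(X)$ fixes $Z$ pointwise but does not fix $x$.
\end{lemma}
\begin{proof}
Suppose first that the orbit of $x$ is not dense, so that the union $Z_1$ of its closure with $Z$ is proper.
Let $\Omega=\{1,\dots,m\}$, take $k$ from Lemma~\ref{lem:room} for $Z_1$, and choose a $k$-separated clopen neighbourhood $F$ of $x$ in $Z_1$ that misses $Z$.
By Proposition~\ref{prop:extend}, there is an embedding $f$ of $Z_1[F,\Omega]$ such that $f\iota_1$ is the inclusion.
Proposition~\ref{prop:glue} gives the required group.

If the orbit of $x$ is dense, then every non-trivial automorphism moves $x$.
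So it is enough to apply the first case to some non-periodic point outside $Z$ that is eventually periodic in both directions.
\end{proof}

\section{Finite quotients are controlled by periodic points}

Throughout this section $N_m(X)\le\Gamma\le\Aut(X)$, and we put $A=\Alt(m)$.

\subsection{A Boolean algebra of replacements}

Fix a vertex of the graph.
Since $\lambda>1$, there are distinct closed paths $a$ and $b$ at this vertex that meet it only at their ends.
Put
$$w_j=a^{m+2}\,b\,a^{j}\,b\,a^{m+1-j}\,b\qquad(1\le j\le m).$$
These paths have the same endpoints and the same length $\ell$.
No two distinct occurrences of them can overlap.
Indeed, an overlap would begin and end at our vertex, and so would be a word in $a$ and $b$.
As a suffix it would end in $b$, and so as a prefix it would begin with $a^{m+2}$.
But $a^{m+2}$ occurs in $w_j$ only at the start.

Let $V_0$ be the set of $x\in X$ such that $x_{[0,\ell)}$ is one of the $w_j$.
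We call the $V_0$-sites of $x$ its {\em holes}.
If $w_j$ occurs at the hole $i$, we call $j$ the {\em label} of that hole.
For $s\in A$, the {\em move} $s_i$ replaces this label by $s(j)$; in the notation of \cite{LSV}, it is the join of the partial bijections $w_{s(j)}w_j^{-1}$, performed at position $i$.
Changing labels neither creates nor destroys holes.
The {\em skeleton} $\sk(x)$ is the point obtained by changing every label of $x$ to $1$.
The map $\sk$ is continuous and commutes with $\sigma$.\\

\noindent
{\bf Definition.} Let $U\subseteq V\subseteq V_0$ be clopen.
We say that $U$ is {\em $V$-stable} if $s_ix\in U$ whenever $x\in U$, $s\in A$ and $i$ is a $V$-site of $x$.
We say that $V$ is {\em stable} if it is $V$-stable, and then $\mathsf B(V)$ denotes the set of its $V$-stable subsets.\\

The set $V_0$ is stable, and $\mathsf B(V_0)$ contains every clopen subset of $V_0$ defined by a condition on the skeleton.
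Let $V$ be stable and let $U\in\mathsf B(V)$.
A move at a $V$-site can be undone by another such move, and so it leaves the set of $U$-sites unchanged.
It follows that $\mathsf B(V)$ is a Boolean algebra of subsets of $V$, and that its members are stable.

For a stable set $U$, define $\gamma_U(s)$ by applying $s_i$ at every $U$-site $i$.
Then $\gamma_U$ is a homomorphism from $A$ to $\Aut(X)$, and so takes its values in $\Gamma$.

\begin{lemma}\label{lem:rules}\mbox{}
\begin{enumerate}
\item If $U,U'\in\mathsf B(V)$ are disjoint, then $\gamma_U(A)$ commutes with $\gamma_{U'}(A)$, and $\gamma_{U\cup U'}(s)=\gamma_U(s)\gamma_{U'}(s)$.
\item Let $g\in\Aut(X)$ and suppose that $U$ and $gU$ are stable.
If $gs_0x=s_0gx$ for all $x\in U$ and $s\in A$, then $g\gamma_U(s)g^{-1}=\gamma_{gU}(s)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The two automorphisms act at disjoint sets of holes, and neither changes those sets.

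(2) The $U$-sites of $x$ are the $gU$-sites of $gx$, and $g$ commutes with any finite product of moves at these sites.
Now pass to the limit.
\end{proof}

\subsection{Localizing a finite quotient}

Let $\rho\colon\Gamma\to Q$ be a homomorphism to a finite group.
Call a stable set $U$ {\em live} if $\rho\gamma_U$ is non-trivial, and hence injective.
For the rest of this section we assume that $V_0$ is live.

\begin{lemma}\label{lem:finite}
Let $V$ be stable.
\begin{enumerate}
\item A family of pairwise disjoint live sets in $\mathsf B(V)$ has at most $|Q|$ members.
\item If $U_1\supseteq U_2\supseteq\cdots$ in $\mathsf B(V)$, then the sequence $\rho\gamma_{U_j}$ is eventually constant, and its eventual value is the same for all such sequences in $\mathsf B(V)$ with the same intersection.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Lemma~\ref{lem:rules}(1), a family with $r$ members gives a subgroup of $Q$ isomorphic to $A^r$.

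(2) By (1), only finitely many of the sets $U_j\setminus U_{j+1}$ are live.
This gives the first claim.
If two sequences have the same intersection then, by compactness, each term of either contains a term of the other.
So we can form one decreasing sequence that has infinitely many terms from each.
\end{proof}

When a live member of $\mathsf B(V_0)$ is partitioned into finitely many members of $\mathsf B(V_0)$, one of the pieces is live.
We partition $V_0$ according to longer and longer central words of the skeleton, choosing a live piece each time.
This produces a skeleton $\zeta$, with a hole at $0$, such that all the sets
$$U_j=\{x\in V_0\colon \sk(x)_{[-j,j]}=\zeta_{[-j,j]}\}$$
are live.
Their intersection is $C=\sk^{-1}(\zeta)$.
Let $\beta\colon A\to Q$ be the eventual value of $\rho\gamma_{U_j}$; it is injective.
Let $E$ be the smallest subshift containing $C$.

\begin{lemma}\label{lem:proper}
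The subshift $E$ is proper.
\end{lemma}
\begin{proof}
Suppose not.
Then all the words $w_1^n$ and $a^n$ occur in points of $C$.
So $\zeta$ has infinitely many holes, and also arbitrarily long intervals without holes.
In particular, $\zeta$ is not periodic, and the sets $\sigma^iC$ are pairwise disjoint.

Choose $r$ with $m^r>|Q|$ and choose distinct non-zero holes $i_1,\dots,i_r$ of $\zeta$.
Put $U=U_j$, where $j$ is so large that $U,\sigma^{i_1}U,\dots,\sigma^{i_r}U$ are pairwise disjoint subsets of $V_0$.
They all belong to $\mathsf B(V_0)$.
For $\omega\in\{1,\dots,m\}^r$, let $U^\omega$ be the set of $x\in U$ in which the hole $i_p$ has label $\omega_p$ for each $p$.
No $i_p$ is a $U$-site of a point of $U$, and so the sets $U^\omega$ form a partition of $U$ in $\mathsf B(U)$.
One of them is therefore live.

Let $s\in A$ and put $g=\gamma_{\sigma^{i_p}U}(s)\in\Gamma$.
On a point of $U$, the automorphism $g$ applies $s$ to the label at $i_p$, leaves the labels at $0$ and at the other $i_q$ alone, and commutes with the moves at $0$.
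Thus $gU^\omega=U^{\omega'}$, where $\omega'$ is obtained by applying $s$ to $\omega_p$.
By Lemma~\ref{lem:rules}(2), all the homomorphisms $\gamma_{U^\omega}$ are conjugate in $\Gamma$.
So all $m^r$ of the sets $U^\omega$ are live, contrary to Lemma~\ref{lem:finite}(1).
\end{proof}

\begin{lemma}\label{lem:germ}
If $g\in\Gamma$ fixes $E$ pointwise, then $\rho(g)$ centralizes $\beta(A)$.
\end{lemma}
\begin{proof}
Let $R$ be a radius for both $g$ and $g^{-1}$.
By compactness there is a $j_0$ such that every point of $V=U_{j_0}$ agrees on $[-\ell-2R,\ell+2R]$ with a point of $C$.
Let $x\in V$ and $s\in A$, so that $s_0x\in V$ as well.
Since $g$ fixes $C$ pointwise, it changes neither $x$ nor $s_0x$ on $[-\ell-R,\ell+R]$.
Outside that interval, $gs_0x$ agrees with $gx$.
The same is true of $g^{-1}$.
Hence
\begin{equation}\label{eq:commute}
g^{\pm1}x\in V_0\quad\text{and}\quad g^{\pm1}s_0x=s_0g^{\pm1}x\qquad(x\in V,\ s\in A).
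\end{equation}

The sets $gU_j$ decrease to $gC=C$.
So for large $j$ both $U_j$ and $gU_j$ lie in $V$, and clearly $U_j\in\mathsf B(V)$.
We claim that $gU_j\in\mathsf B(V)$.
Let $x\in gU_j$ and let $i$ be a $V$-site of $x$.
By \eqref{eq:commute}, applied to $\sigma^ix$, the position $i$ is a hole of $g^{-1}x$ and $g^{-1}s_ix=s_ig^{-1}x$.
This point lies in $U_j$, because $U_j$ is $V_0$-stable.
The claim follows.

By Lemma~\ref{lem:finite}(2), we have $\rho\gamma_{gU_j}=\rho\gamma_{U_j}=\beta$ for large $j$.
But $\gamma_{gU_j}(s)=g\gamma_{U_j}(s)g^{-1}$ by \eqref{eq:commute} and Lemma~\ref{lem:rules}(2).
Thus $\rho(g)$ commutes with $\beta(s)$.
\end{proof}

Choose $m'\ge m$ with $m'!/2>|Q|$, so that $N_{m'}(X)\le\ker\rho$.
By Lemma~\ref{lem:proper}, we may apply Proposition~\ref{prop:homogeneous} to $E$ and $m'$, obtaining an integer $k$.
Suppose that $g\in\Gamma$ fixes $X^{<k}$ pointwise.
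The restriction of $g$ to $E$ agrees with the inclusion on $E^{<k}$, and so it is also the restriction of some $g'\in N_{m'}(X)$.
By Lemma~\ref{lem:germ}, the element $\rho(g)=\rho(g'^{-1}g)$ centralizes $\beta(A)$.
This establishes the following.

\begin{theorem}\label{thm:congruence}
Let $N_m(X)\le\Gamma\le\Aut(X)$, and let $\rho$ be a homomorphism from $\Gamma$ to a finite group that is non-trivial on $\gamma_{V_0}(A)$.
Then there are an integer $k$ and a non-trivial subgroup of $\rho(\Gamma)$ that is centralized by $\rho(g)$ whenever $g\in\Gamma$ fixes $X^{<k}$ pointwise.
\end{theorem}

\section{The group remembers its long periodic orbits}

We first describe the sets $P_n(X)$ in terms of the group and one of its finite subgroups.

\begin{proposition}\label{prop:recognize}
Let $N_m(X)\le\Gamma\le\Aut(X)$.
Suppose that $\Gamma$ induces a giant on a sufficiently large finite set $\Delta$, and that $\gamma_{V_0}(A)$ acts non-trivially on $\Delta$.
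Then $\Delta$ is isomorphic as a $\Gamma$-set to $P_n(X)$ for some $n$.
\end{proposition}
\begin{proof}
Let $\rho\colon\Gamma\to\Sym(\Delta)$ be the action and take $k\ge2$ as in Theorem~\ref{thm:congruence}.
The pointwise stabilizer $K$ of $X^{<k}$ is normal in $\Gamma$, and $\rho(K)$ has non-trivial centralizer.
Hence $\rho(K)=1$.

Let $\Gamma_n$ be the kernel of the action of $\Gamma$ on $P_n(X)$, and put $J=\bigcap_{n<k}\Gamma_n$.
Then $[J,J]\le K$, and so $\rho(J)$ is abelian.
Suppose that $\rho(\Gamma_n)\ne1$ for every $n<k$.
Then each of these groups contains the perfect group $\Alt(\Delta)$.
So does $\rho(J)$, since $J$ contains the iterated commutator of the normal subgroups $\Gamma_n$.
This is a contradiction.

Thus $\rho$ factors through the group induced by $\Gamma$ on some $P_n(X)$.
If $\Delta$ is sufficiently large then so is $n$, and this group is a giant by Lemma~\ref{lem:giant}.
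A surjection between giants is an isomorphism, and is therefore induced by a bijection.
\end{proof}

\begin{proposition}\label{prop:long}
Let $\Phi\colon\Gamma\to\Gamma'$ be an isomorphism between large subgroups of $\Aut(X)$ and $\Aut(Y)$.
For all large $n$ there is a bijection $\theta\colon P_n(X)\to P_n(Y)$ such that $\theta(gO)=\Phi(g)\theta(O)$ for all $g\in\Gamma$ and $O\in P_n(X)$.
\end{proposition}
\begin{proof}
Choose $m$ with $N_m(X)\le\Gamma$, and let $\Gamma$ act on $P_n(Y)$ through $\Phi$.
The points fixed by the perfect group $\Phi(\gamma_{V_0}(A))$ form a proper subshift of $Y$.
Having smaller entropy, this subshift omits some orbit of length $n$ for every large $n$, and the group does not stabilize such an orbit.
By Lemma~\ref{lem:giant} and Proposition~\ref{prop:recognize}, for every large $n$ the $\Gamma$-set $P_n(Y)$ is isomorphic to some $P_{n'}(X)$.
The same holds with $X$ and $Y$ interchanged.

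Put $\log\kappa=h(Y)$.
We have $|P_n(X)|\sim\lambda^n/n$ and $|P_n(Y)|\sim\kappa^n/n$, and so both sequences are eventually strictly increasing.
We have just seen that they take the same large values.
Hence there is an integer $c$ such that $n'=n+c$ for all large $n$.
Taking $n$th roots in $|P_{n+c}(X)|=|P_n(Y)|$ gives $\lambda=\kappa$.
The ratio of the two sides then tends to $\lambda^c$, and so $c=0$.
\end{proof}

This already shows that the group determines the entropy, which is all that is needed for full shifts.

\section{The group remembers all its periodic orbits}

The short orbits need a different argument.
We shall find them inside limits of long ones.

We say that periodic orbits $O_j$ {\em converge} to the subshift $Z$ if, for each $t$, we have $\Lg_t(O_j)=\Lg_t(Z)$ for all large $j$.
Every sequence of periodic orbits in $X$ has a convergent subsequence.
Since finite subshifts are of finite type, the limit is infinite precisely when the lengths tend to infinity.\\

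\noindent
{\bf Definition.} Let $\mathcal C(X)$ be the set of infinite subshifts of $X$ that are limits of periodic orbits.\\

Let $p$ be a periodic point with orbit $O$, and let $x\ne p$ differ from $p$ in finitely many positions.
The closure of the orbit of $x$ is the union of that orbit with $O$.
We call it a {\em loop at $O$}.
There are infinitely many loops at $O$, and any two of them intersect in $O$.

\begin{lemma}\label{lem:limits}\mbox{}
\begin{enumerate}
\item If $Z_1,Z_2\in\mathcal C(X)$, then $Z_1\cup Z_2\in\mathcal C(X)$ if and only if $Z_1\cap Z_2\ne\varnothing$.
\item The non-periodic points are dense in each member of $\mathcal C(X)$.
\item Infinite minimal subshifts and loops belong to $\mathcal C(X)$.
\item If $O_j$ converges to a loop at $O$, then $|O|$ divides $|O_j|$ for all large $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Disjoint subshifts have no long words in common, and so a periodic orbit close to their union takes all its long words from one of them.
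Thus no member of $\mathcal C(X)$ is a union of two disjoint non-empty subshifts.
If $Z_1$ meets $Z_2$, take periodic orbits with the same words of length $t$ as $Z_1$ and $Z_2$, and splice them along a common word of length $t$.

(2) Let $p\in Z\in\mathcal C(X)$ be periodic, with orbit $O$.
If $p$ were isolated, then $Z$ would be the disjoint union of the subshifts $O$ and $Z\setminus O$.
So there are other points of $Z$ that agree with $p$ on arbitrarily long central intervals.
Shift the nearest disagreement to the origin and pass to a limit.
We obtain a point of $Z$ that agrees with a point of $O$ on a half-line but is not equal to it.
It is not periodic, and its orbit accumulates at $p$.

(3) In each case there is a word of the subshift that contains all its words of length $t$, and begins and ends with the same one.
Close this word up into a periodic orbit.

(4) In the notation above, the function that sends $\sigma^ix$ and $\sigma^ip$ to $i$ modulo $|O|$ is continuous on the loop, and increases by $1$ under $\sigma$.
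It is given by a local rule, which has the same property on $O_j$ for large $j$.
\end{proof}

Let $\Phi\colon\Gamma\to\Gamma'$ and $\theta$ be as in Proposition~\ref{prop:long}.
For a subshift $Z$ of $X$, let $\mathcal S(Z)$ be the set of finite perfect subgroups of $\Gamma$ that fix $Z$ pointwise.
We use the same notation for $Y$ and $\Gamma'$.
Clearly $\mathcal S(Z_1\cup Z_2)=\mathcal S(Z_1)\cap\mathcal S(Z_2)$.
If the non-periodic points are dense in $Z_1$, then Lemma~\ref{lem:separate} gives
\begin{equation}\label{eq:galois}
Z_1\subseteq Z_2\iff\mathcal S(Z_2)\subseteq\mathcal S(Z_1).
\end{equation}

\begin{proposition}\label{prop:lattice}
There is a $\Phi$-equivariant bijection $\Theta\colon\mathcal C(X)\to\mathcal C(Y)$ such that $O_j$ converges to $Z$ if and only if $\theta(O_j)$ converges to $\Theta(Z)$.
Both $\Theta$ and its inverse preserve inclusion and disjointness.
\end{proposition}
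\begin{proof}
Let $O_j$ converge to $Z\in\mathcal C(X)$, and let $H\le\Gamma$ be finite and perfect.
The fixed points of $H$ form a subshift of finite type.
So $H\in\mathcal S(Z)$ if and only if $H$ fixes $O_j$ pointwise for all large $j$; since $H$ is perfect, this says that $H$ stabilizes $O_j$ for all large $j$.
By equivariance, the limit $W\in\mathcal C(Y)$ of any convergent subsequence of $\theta(O_j)$ satisfies $\mathcal S(W)=\Phi(\mathcal S(Z))$.
By \eqref{eq:galois} and Lemma~\ref{lem:limits}(2), this determines $W$, and we put $\Theta(Z)=W$.
The same construction applied to $\theta^{-1}$ gives the inverse of $\Theta$.

Equivariance is inherited from $\theta$, and inclusion is preserved by \eqref{eq:galois}.
By \eqref{eq:galois} and Lemma~\ref{lem:limits}(1), two members $Z_1,Z_2$ meet if and only if $\mathcal S(Z_1)\cap\mathcal S(Z_2)=\mathcal S(Z)$ for some $Z\in\mathcal C(X)$.
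So disjointness is preserved too.
\end{proof}

We come to our main theorem.

\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be mixing shifts of finite type, each with more than one point.
Let $\Phi$ be an isomorphism from a large subgroup of $\Aut(X)$ to a large subgroup of $\Aut(Y)$.
Then there is a $\Phi$-equivariant, length-preserving bijection from the set of all periodic orbits of $X$ to the set of all periodic orbits of $Y$.
\end{theorem}
\begin{proof}
Call $Z\in\mathcal C(X)$ {\em pointed} if it contains exactly one minimal subshift, where periodic orbits count as minimal.
By Lemma~\ref{lem:limits}(3), every minimal subshift lies in a pointed member.
A subshift meets a pointed member if and only if it contains the minimal subshift of that member.
It follows that $Z$ is pointed if and only if any two members of $\mathcal C(X)$ that meet $Z$ also meet each other.
It also follows that two pointed members meet if and only if they have the same minimal subshift.

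By Proposition~\ref{prop:lattice}, we therefore obtain an equivariant bijection $\theta_0$ between the minimal subshifts of $X$ and those of $Y$ such that
$$S\subseteq Z\iff\theta_0(S)\subseteq\Theta(Z)\qquad(Z\in\mathcal C(X)).$$
An infinite minimal subshift is the least member of $\mathcal C(X)$ that contains it.
There is no least member containing a given periodic orbit, as we see by intersecting two loops.
Hence $\theta_0$ restricts to a bijection between the periodic orbits.

It remains to compare lengths.
Let $O$ have length $d$ and let $\theta_0(O)$ have length $d'$.
Choose a loop $Z$ at $O$, and periodic orbits $O'_j$ converging to $\Theta(Z)$.
Since $\theta_0(O)\subseteq\Theta(Z)$, the orbits $O'_j$ contain longer and longer words of $\theta_0(O)$.
In the closed path defining $O'_j$, lengthen one such word by one more period of $\theta_0(O)$.
We obtain periodic orbits $O''_j$ that also converge to $\Theta(Z)$, where $|O''_j|$ divides $|O'_j|+d'$.
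Both $\theta^{-1}(O'_j)$ and $\theta^{-1}(O''_j)$ converge to $Z$, and $\theta$ preserves length.
By Lemma~\ref{lem:limits}(4), the integer $d$ divides both $|O'_j|$ and $|O''_j|$ for large $j$.
Thus $d$ divides $d'$, and by symmetry $d=d'$.
\end{proof}

\section{Invariants of the group $\Aut(X)$, and two series of examples}

Two groups are {\em abstractly commensurable} if they have isomorphic subgroups of finite index.
Such subgroups of $\Aut(X)$ are large, and the reciprocal of the zeta function of $X_M$ is
$$\det(I-tM)=\prod_{n\ge1}(1-t^n)^{|P_n(X_M)|}.$$
Theorem~\ref{thm:main} now yields the following.

\begin{corollary}\label{cor:zeta}
Let $M$ and $M'$ be primitive matrices of non-negative integers with spectral radii greater than $1$.
If $\Aut(X_M)$ and $\Aut(X_{M'})$ are isomorphic, or merely abstractly commensurable, then $\det(I-tM)=\det(I-tM')$.
In particular, $X_M$ and $X_{M'}$ have the same entropy.
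\end{corollary}

Putting $t=1$, we see that $\Aut(X_M)$ determines the order of the cokernel of $I-M$.
Up to transposing $M$, this cokernel is the $0$th homology group used in \cite{LSV}, in the case of a graph of rank one.

\subsection{Examples distinguished by their entropy}

The full shift on $n$ symbols is given by the $1\times1$ matrix $(n)$, whose polynomial is $1-nt$.
This settles the problem of Boyle, Lind and Rudolph.

\begin{corollary}\label{cor:full}
Let $m,n\ge2$.
The automorphism groups of the full shifts on $m$ and $n$ symbols are abstractly commensurable if and only if $m=n$.
In particular,
$$\Aut(\{0,1\}^{\mathbb Z})\not\cong\Aut(\{0,1,2\}^{\mathbb Z}).$$
\end{corollary}

\subsection{Examples distinguished by their fixed points}

For $R\ge1$, let $M_R$ be the $(R+1)\times(R+1)$ matrix with $3$ on the diagonal and $2$ elsewhere.
It is the adjacency matrix of each colour in the higher rank graphs $C_{k,R}$ of \cite{LSV}, and
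$$\det(I-tM_R)=\big(1-(2R+3)t\big)(1-t)^R .$$
So $X_{M_R}$ and the full shift on $2R+3$ symbols have the same entropy, and the same number of orbits of every length $n\ge2$.
Counting long orbits cannot separate them.
They do, however, have different numbers of fixed points, and so their automorphism groups are not abstractly commensurable by Corollary~\ref{cor:zeta}.

\begin{thebibliography}{99}

\bibitem{Boy83} M. Boyle, Lower entropy factors of sofic systems, {\em Ergodic Theory Dynam. Systems} {\bf 3} (1983), 541--557.

\bibitem{Boy08} M. Boyle, Open problems in symbolic dynamics, {\em Contemp. Math.} {\bf 469} (2008), 69--118.

\bibitem{BK} M. Boyle, W. Krieger, Automorphisms and subsystems of the shift, {\em J. Reine Angew. Math.} {\bf 437} (1993), 13--28.

\bibitem{BLR} M. Boyle, D. Lind, D. Rudolph, The automorphism group of a shift of finite type, {\em Trans. Amer. Math. Soc.} {\bf 306} (1988), 71--114.

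\bibitem{ES} J. Epperlein, S. Schmieding, preprint on isomorphisms between stabilized automorphism groups of full shifts, arXiv, 2024.

\bibitem{HKS} Y. Hartman, B. Kra, S. Schmieding, The stabilized automorphism group of a subshift, {\em Int. Math. Res. Not.} (2022), 17112--17186.

\bibitem{Hed} G. A. Hedlund, Endomorphisms and automorphisms of the shift dynamical system, {\em Math. Systems Theory} {\bf 3} (1969), 320--375.

\bibitem{KR} K. H. Kim, F. W. Roush, On the automorphism groups of subshifts, {\em Pure Math. Appl. Ser. B} {\bf 1} (1990), 203--230.

\bibitem{Kri} W. Krieger, On the subsystems of topological Markov chains, {\em Ergodic Theory Dynam. Systems} {\bf 2} (1982), 195--202.

\bibitem{LSV} M. V. Lawson, A. Sims, A. Vdovina, Higher dimensional generalizations of the Thompson groups via higher rank graphs, arXiv, 2020.

\bibitem{LM} D. Lind, B. Marcus, {\em An introduction to symbolic dynamics and coding}, Cambridge University Press, 1995.

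\bibitem{Lot} M. Lothaire, {\em Combinatorics on words}, Addison-Wesley, 1983.

\bibitem{Mat} H. Matui, Topological full groups of one-sided shifts of finite type, {\em J. Reine Angew. Math.} {\bf 705} (2015), 35--84.

\bibitem{Nek} V. Nekrashevych, Simple groups of dynamical origin, {\em Ergodic Theory Dynam. Systems} {\bf 39} (2019), 707--732.

\bibitem{Ryan} J. P. Ryan, The shift and commutativity, {\em Math. Systems Theory} {\bf 6} (1972), 82--85; II, {\em ibid.} {\bf 8} (1974), 249--250.

\bibitem{Sch} S. Schmieding, Local $\mathcal P$ entropy and stabilized automorphism groups of subshifts, {\em Invent. Math.} {\bf 227} (2022), 963--995.

\end{thebibliography}

\end{document}
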